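\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\bm}{{\boldsymbol\mu}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\tr}{tr}

\title[A Horn recursion for Galois groups]{A Horn recursion for the Galois
groups of Schubert problems on orthogonal Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The structure constants for Schur $P$-functions count the solutions to Schubert
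problems on the maximal orthogonal Grassmannians. We determine the Galois group
of every such problem, by a recursion on the Horn inequalities that hold with
equality. The group is always an iterated wreath product. Each factor is a
symmetric group in its natural action, or a Weyl group of type $B$ or $D$ acting
on the vertices of a cube or half-cube. In particular, the Galois group is the
full symmetric group whenever it is doubly transitive, and whenever the
inequalities are strict.
\end{abstract}

\maketitle

\section*{Introduction}

A Schubert problem asks for the linear spaces that have given positions with
respect to general flags. On the orthogonal Grassmannian, its number of
solutions is a Littlewood-Richardson number for Schur $P$-functions~\cite{Pr}.
Purbhoo and Sottile~\cite{PSa,PS} found a Horn recursion that decides whether
there are any solutions. When there are, moving the flags permutes them. The
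resulting monodromy group is the Galois group of the equations~\cite{Ha}, and it
records whatever structure the solutions have.
\[
  \mbox{What is the Galois group of a Schubert problem?}
\]

This has been studied mainly for ordinary Grassmannians. Vakil~\cite{Va} gave a
criterion for the group to contain the alternating group, and he and Derksen
found problems whose group is a symmetric group acting on subsets. The group
contains the alternating group for all problems of $2$-planes~\cite{BMS}, and is
doubly transitive for all problems of $3$-planes~\cite{SW}. Wreath products
appear for $4$-planes~\cite{MSW,SWY}. Mart\'in del Campo, Sottile, and
Williams~\cite{MSW} observed that every known group is either the full symmetric
group or is not doubly transitive. The survey~\cite{SY} describes the
expectation that in type $A$ only iterated wreath products of symmetric groups
occur. We know of no earlier general result for orthogonal Grassmannians.

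Our main result, Theorem~\ref{T:main}, answers the question for every Schubert
problem on every maximal orthogonal Grassmannian. The dichotomy of~\cite{MSW}
holds, and the groups are iterated wreath products. The factors are not those
seen in type $A$. Actions on subsets are absent, and Weyl groups of types $B$
and $D$ take their place.

The Horn recursion decides whether a certain determinant, built from tangent
spaces to Schubert varieties, is identically zero. This point of view is due to
Belkale~\cite{Be} and was extended to our setting in~\cite{PS}. When the
determinant is not identically zero, its zeroes are where solutions collide. We
show that if two collisions occur at a general point of the same divisor, then
the colliding solutions share a subspace on which a Horn inequality is an
equality. The Galois group is generated by loops around these divisors, and so
these subspaces control it.

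We borrow several other ideas. Our use of general subobjects follows
Schofield~\cite{Sc}, semistability of filtered spaces follows Faltings and
W\"ustholz~\cite{FW}, and Section~\ref{S:tight} adapts the stable decomposition
of Derksen and Weyman~\cite{DW}. That an equality among the Horn inequalities
factors an ordinary Littlewood-Richardson number was shown in~\cite{DW,KTT}.
Lemma~\ref{L:symplectic} is a variant of results of Belkale and Kumar~\cite{BK}
and Sottile~\cite{So} on general isotropic flags.

We state the recursion combinatorially in Section~\ref{S:statement} and prove it
in Sections~\ref{S:systems}--\ref{S:proof}. The last section explains why the
Lagrangian Grassmannian, which we do not treat, is different.

\section{The recursion for Galois groups}\label{S:statement}

Give $V=\C^{2n}$ a non-degenerate symmetric form, and let $X=OG(n)$ be one of
the two families of isotropic $n$-planes. Its Schubert varieties are indexed by
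strict partitions $\lambda$ with $\lambda_1<n$. We regard $\lambda$ as the graph
on $\{1,\dotsc,n\}$ with edges $\{j,l\}$ for $j<l\leq j+\lambda_j$. The edges
are the boxes of the shifted diagram, and deleting a vertex is the operation of
crossing out a row and column in~\cite{PSa}. What remains is again the graph of
a strict partition. Transposing two vertices of equal degree is an automorphism
of the graph.

A \emph{Schubert problem} is a list $\bl=(\lambda^1,\dotsc,\lambda^s)$ with
$\sum|\lambda^i|=\binom n2$. Let $d(\bl)$ be the number of points in the
intersection of general $SO(V)$-translates of the Schubert varieties. The
problem is \emph{feasible} if $d(\bl)>0$, and then $G(\bl)$ is its Galois group,
as a permutation group on these points. When $n=0$ there is one solution.

\begin{definition}
 A \emph{profile} of rank $r$ is a list $\delta=(\delta^1,\dotsc,\delta^s)$ of
 multisets $\delta^i_1\geq\dotsb\geq\delta^i_r$ of integers. Write $|\delta|$
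 for the sum of all entries, and $k\delta$ for the profile with each entry
 repeated $k$ times. We call $\delta$ \emph{rigid} if exactly $r^2-1$ triples
 $(i,j,l)$ have $\delta^i_j>\delta^i_l$.

 Let $0<q\leq r$ and let $\alpha^1,\dotsc,\alpha^s\subset q\times(r-q)$ be
 partitions whose Schubert classes have non-zero product on the ordinary
 Grassmannian $Gr(q,r)$. Keeping the entries of $\delta^i$ in positions
 $r-q+a-\alpha^i_a$, for $a=1,\dotsc,q$, gives a \emph{subprofile} of $\delta$.
\end{definition}

Subprofiles can be listed using the classical Horn recursion. The vertex degrees
of $\lambda^1,\dotsc,\lambda^s$ form a profile of rank $n$. If $\bl$ is
feasible, each of its subprofiles $\delta$ satisfies the Horn inequality
\begin{equation}\label{E:Horn}
   |\delta|\ \leq\ (n-1)\operatorname{rank}\delta\,.
\end{equation}

\begin{definition}
 Such a subprofile $\delta$ is \emph{tight} if~\eqref{E:Horn} is an equality.
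 It is \emph{minimal} if, in addition, \eqref{E:Horn} is strict for every
 subprofile of $\delta$ of smaller rank. For $\delta$ tight, let
 $\bl\setminus\delta$ be obtained by deleting from each $\lambda^i$ vertices
 whose degrees are the entries of $\delta^i$.
\end{definition}

The whole profile is tight, so minimal profiles exist. We will see that
$\bl\setminus\delta$ is a feasible problem on a smaller orthogonal Grassmannian.

Let $S_N$ be the symmetric group acting on $N$ points. Let $B_k$ be the group of
signed permutations acting on the $2^k$ vectors $(\pm1,\dotsc,\pm1)$. Let $D_k$
be the permutation group that those with an even number of sign changes induce
on the $2^{k-1}$ vectors with an even number of minus signs. If $\Gamma$
permutes $N$ points, the wreath product $G\wr\Gamma=G^N\rtimes\Gamma$ acts on
$N$ copies of the set permuted by $G$.

\begin{theorem}[Horn recursion for Galois groups]\label{T:main}
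 Let $\bl$ be a feasible Schubert problem on $OG(n)$ and let $\delta$ be a
 minimal profile.
 \begin{enumerate}
  \item If $\delta$ is rigid and $d(\bl)=d(\bl\setminus\delta)$, then
    $G(\bl)=G(\bl\setminus\delta)$.
  \item If $\delta$ is not rigid, let $k$ be the largest integer with $k\delta$
    tight, and set $N=d(\bl)/d(\bl\setminus k\delta)$. Then
    \[
       G(\bl)\ =\ G(\bl\setminus k\delta)\wr\Gamma\,.
    \]
    Here $\Gamma=S_N$, unless $k\geq2$ and $d(\bl)=2d(\bl\setminus\delta)$. In
    that case either $N=2^k$ and $\Gamma=B_k$, or $N=2^{k-1}$ and $\Gamma=D_k$.
  \item If no minimal profile falls under {\rm(1)} or {\rm(2)}, then $\delta$ is
    the only minimal profile, and $G(\bl)=G(\bl\setminus\delta)\wr S_N$ with
    $N=d(\bl)/d(\bl\setminus\delta)$.
 \end{enumerate}
\end{theorem}

\begin{corollary}
 The Galois group of a Schubert problem on $OG(n)$ is an iterated wreath product
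 of groups $S_N$, $B_k$, and $D_k$. It is the full symmetric group if it is
 doubly transitive, or if the number of solutions is prime, or
 if~\eqref{E:Horn} is strict in every rank less than $n$. It is never the
 alternating group on three or more solutions.
\end{corollary}

\begin{proof}
 The first statement follows by induction on $n$. A wreath product of two
 non-trivial groups is imprimitive. The groups $B_k$ and $D_k$ preserve distance
 in the cube, so the only doubly transitive ones are $B_1=D_2=S_2$ and
 $D_3=S_4$. If the inequalities are strict, then the whole profile is minimal
 and $k=1$.
\end{proof}

\begin{example}
 Let $\bm$ be a feasible problem on $OG(m)$, let $k\geq2$, and set $n=3k+m$.
 Form $\bl$ by adjoining to $\bm$ three copies of
 $(2k{+}m{-}1,\,2k{+}m{-}2,\dotsc,k{+}m)$. These ask that $H$ meet three general
 isotropic $2k$-planes $E_1,E_2,E_3$ in dimension $k$.

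 The form identifies $E_2$ and $E_3$ with $E_1^*$, and so gives a general
 bilinear form $\beta$ on $E_1^*$. Three mutually orthogonal $k$-planes in the
 $E_i$ amount to a $\beta$-isotropic $k$-plane. Such a plane is spanned by
 eigenvectors of $\beta^{-1}\beta^T$, one for each pair of reciprocal
 eigenvalues. Thus $d(\bl)=2^kd(\bm)$ if $m>0$. If $m=0$, changing one
 eigenvector changes the family of $H$, and $d(\bl)=2^{k-1}$.

 Put $a=2k+m-1$. Let $\delta$ be $(a,k,0)$ for the three new conditions and
 $(0,0,0)$ for the others. It is the subprofile given by three copies of
 $(a{-}1,k{-}1,0)$ on $Gr(3,n)$, and it is tight and not rigid. It is minimal,
 as its subprofiles of ranks one and two have sums at most $\max\{a,2k\}$ and
 $\max\{2a+k,a+3k\}$, while $n-1=a+k$. Deleting $\delta$ replaces $k$ by $k-1$.
 Hence
 \[
   G(\bl)\ =\ D_k\quad\mbox{if $m=0$},\qquad
   G(\bl)\ =\ G(\bm)\wr B_k\quad\mbox{if $m>0$}.
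 \]
 So all of the groups $B_k$ and $D_k$ occur, as do wreath products of any
 length.
\end{example}

\section{Filtered vector spaces}\label{S:systems}

\subsection{Systems}
A \emph{system} is a finite-dimensional vector space $A$ with $s$ decreasing
filtrations $A^i_{\geq x}$, indexed by real numbers $x$. The jumps of a
filtration are its \emph{weights}, and the \emph{type} of $A$ is the list of $s$
multisets of weights. We add types by taking unions. The systems of type
$\alpha$ on a fixed space form a product $\Fl(\alpha)$ of flag manifolds.
Subspaces, quotients, duals, and tensor products of systems are systems. A
\emph{morphism} is a linear map that respects the filtrations.

Let $\sH^0(A)$ and $\sH^1(A)$ be the kernel and cokernel of
$A\to\bigoplus_iA/A^i_{\geq0}$. The difference $\chi(A)$ of their dimensions
depends only on the type, and $A$ is \emph{acyclic} if both vanish. A subspace
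gives a six-term exact sequence, and any surjective morphism is surjective on
$\sH^1$. Dually,
\begin{equation}\label{E:dual}
  \sH^1(A^*)^*\ =\
  \bigl\{(\xi_1,\dotsc,\xi_s)\mid \xi_i\in A^i_{>0},\ \textstyle\sum\xi_i=0\bigr\}\,.
\end{equation}
Write $\Hom(A,B)$, $\Ext(A,B)$, and $\langle A,B\rangle$ for $\sH^0$, $\sH^1$,
and $\chi$ of $A^*\otimes B$. The last is a bilinear form on types. If $\alpha$
has dimension $a$ and weight multiplicities $m_{i,x}$, then
\begin{equation}\label{E:form}
  \langle\alpha,\alpha\rangle\ =\
  a^2-\tfrac12\sum_i\Bigl(a^2-\sum_x m_{i,x}^2\Bigr)\,.
\end{equation}

The pairs $U\subset A$ of given types form a smooth irreducible
\emph{incidence variety}. Locally on the Grassmannian it is fibered, with smooth
irreducible fibers, over the space of all pairs of systems $(U,A/U)$. The same
holds for chains of subspaces. The differential of the map that forgets $U$ has
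kernel $\Hom(U,A/U)$ and cokernel $\Ext(U,A/U)$. For example, if $\Ext(A,A')$
and $\Ext(A',A)$ vanish, then a general system with the type of $A\oplus A'$ is
a direct sum of general systems of the two types.

Call $A$ \emph{unobstructed} if $\Ext(U,A/U)=0$ for every subspace $U$. Then
each subspace deforms with $A$, keeping its type. A general system is
unobstructed, by generic smoothness. By~\eqref{E:dual}, $A$ is obstructed
exactly when there is a non-zero list $\zeta$ with
\begin{equation}\label{E:obstructed}
  \zeta_i\in\End(A)^i_{>0}\,,\qquad \textstyle\sum\zeta_i=0\,,\qquad
  \zeta_i\zeta_j=0\ \mbox{ for all }i,j\,.
\end{equation}
This is a closed condition, and it is preserved by duality.

\begin{lemma}\label{L:free}
 Suppose that $A^*\otimes B$ is acyclic for general $A\in\Fl(\alpha)$ and
 $B\in\Fl(\beta)$. Let $D\subset\Fl(\beta)$ be an irreducible $GL(B)$-stable
 divisor whose general member is unobstructed. Then $A^*\otimes B$ is acyclic
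 for general $(A,B)\in\Fl(\alpha)\times D$.
\end{lemma}

\begin{proof}
 If not, $\Fl(\alpha)\times D$ is a component of the locus where
 $\Hom(A,B)\neq0$. Take a general point of it and a morphism $\varphi\neq0$. The
 stabilizer of $\varphi$ in $GL(A)\times GL(B)$ is connected and maps onto the
 stabilizer of $\varphi(A)$. Acting by it independently on the $s$ pairs of
 filtrations keeps us in this component. So $D$ contains every system with a
 subspace of the same type as $\varphi(A)$. As $B$ is unobstructed, these fill a
 neighborhood of $B$, which is absurd.
\end{proof}

\subsection{The orthogonal Grassmannian}\label{S:OG}
For each $\lambda^i$ choose weights $x_1\geq\dotsb\geq x_n$ so that $\{j,l\}$ is
an edge exactly when $x_j+x_l>0$. One choice consists of $0$, the parts of
$\lambda^i$, and the negatives of the other positive integers less than $n$. Let
$\tau$ be the resulting type. Write $V=H\oplus H^*$ with $H\in X$, filter $H$
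with the $i$th weights and $H^*$ dually, and let $R_i$ be the $SO(V)$-orbit of
this filtration of $V$. The product $R=\prod R_i$ of flag manifolds is simply
connected.

A point $E=(E^1,\dotsc,E^s)$ of $R$ makes $V$ a self-dual system, with
$V/H\cong H^*$ for every $H\in X$. The $H$ whose $i$th weights are those of
$\tau$ form one orbit $\Omega^\circ(E^i)$ of the stabilizer of $E^i$. Its
tangent space is $(\wedge^2H^*)^i_{\geq0}\subset\wedge^2H^*=T_HX$. This consists
of the skew matrices vanishing in the boxes of $\lambda^i$, so the closure
$\Omega(E^i)$ is the Schubert variety indexed by $\lambda^i$.

Let $Y$ be the irreducible variety of pairs $(E,H)$ with
$H\in\bigcap\Omega(E^i)$, and $Y^\circ$ the smooth open subset where $H$ has
type $\tau$. Then $G(\bl)$ is the monodromy group of the proper map
$\pi\colon Y\to R$. Locally on $X$, the variety $Y^\circ$ is fibered over
$\Fl(\tau)$ with smooth irreducible fibers. On $Y^\circ$ the kernel and cokernel
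of $d\pi$ are $\sH^0(\wedge^2H^*)$ and $\sH^1(\wedge^2H^*)$, and the Jacobian is
the determinant $c$ of the map defining them. This gives the criterion
of~\cite{PS}: \emph{$\bl$ is feasible if and only if $\wedge^2H^*$ is acyclic
for a general system $H$ of type $\tau$.}

Set $\theta(A)=\chi(\wedge^2A^*)$. A subspace $U\subset A$ filters $\wedge^2A^*$
with successive pieces
\begin{equation}\label{E:pieces}
   \wedge^2(A/U)^*\,,\qquad U^*\otimes(A/U)^*\,,\qquad \wedge^2U^*\,.
\end{equation}
If $\wedge^2A^*$ is acyclic, then the first has no $\sH^0$ and the last has no
$\sH^1$. Thus
\begin{equation}\label{E:theta}
   \theta(U)\ \geq\ 0\ \geq\ \theta(A/U)\,,
\end{equation}
and if both are zero then all three pieces are acyclic. The inequalities
of~\cite{PSa} for $P$-functions have the form $\theta(U)\geq0$.

\subsection{Tight subspaces}\label{S:tight}
From now on $\bl$ is feasible. Averaging the weights over the automorphisms of
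each graph, we may assume that the degree of a vertex is a strictly increasing
function of its weight. We then identify types whose weights occur in $\tau$
with profiles. By Kleiman's theorem~\cite{Kl}, the subprofiles of a type are the
types of the non-zero subspaces of a general system. By~\eqref{E:form}, $\delta$
is rigid when $\langle\delta,\delta\rangle=1$.

For $A$ with profile $\alpha$, put $w(A)=(n-1)\dim A-|\alpha|$. Counting edges
shows that $w(U)=\theta(U)-\theta(H/U)$ for a subspace $U$ of a system $H$ of
type $\tau$. So~\eqref{E:theta} proves~\eqref{E:Horn}. It also shows that for
general $H$, the pieces~\eqref{E:pieces} are acyclic when $w(U)=0$. In
particular, $\bl\setminus\delta$ is feasible when $\delta$ is tight.

A system $A$ is \emph{semistable} if $w(A)=0$ and $w(U)\geq0$ for all subspaces.
Those with $w(U)=0$ are \emph{tight}. An unobstructed system of type $\tau$ is
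semistable. A bijective morphism that is not an isomorphism strictly lowers $w$.
It follows as usual that semistable systems form an abelian category whose
subobjects are the tight subspaces. Its simple objects are called \emph{stable},
and by the \emph{factors} of a system we mean its composition factors. The
minimal profiles are the types of the stable subspaces of a general $H$. A
stable system of type $\delta$ has only scalar endomorphisms, so its orbit in
$\Fl(\delta)$ has codimension $1-\langle\delta,\delta\rangle$.

\begin{lemma}\label{L:factors}
 Let $A_1,\dotsc,A_m$ be the factors of a general system $H$ of type $\tau$.
 \begin{enumerate}
  \item They are jointly general. In particular, a non-rigid factor occurs once.
  \item The systems $\wedge^2A_j^*$, and $A_j^*\otimes A_l^*$ for $j\neq l$, are
    acyclic.
  \item A semistable system with the type of a rigid factor is isomorphic to it.
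  \item If a stable subspace $S$ occurs once as a factor, then $S^*\otimes A$ is
    acyclic for every other factor $A$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 (1) For some sequence of types, a dense set of systems has a composition series
 of that kind. The incidence variety of such chains is irreducible, so each of
 its non-empty open subsets dominates $\Fl(\tau)$.

 (2) Let $H_j$ be the terms of the series. As $A_l$ is a quotient of $H_l$ and a
 subspace of $H/H_{l-1}$, \eqref{E:theta} gives $\theta(A_l)=0$.
 Using~\eqref{E:pieces} for $H_{l-1}\subset H_l$, both $\wedge^2A_l^*$ and
 $H_{l-1}^*\otimes A_l^*$ are acyclic. Hence $\sH^1(H_j^*\otimes A_l^*)=0$ for
 $j<l$. Summing over $l>j$, the numbers $\chi(H_j^*\otimes A_l^*)$ add up to
 $\chi(H_j^*\otimes(H/H_j)^*)=0$. So these systems are acyclic, and therefore so
 is $A_j^*\otimes A_l^*$.

 (3) Since $\langle\alpha,\alpha\rangle=1$, it receives a non-zero morphism from
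 the factor.

 (4) Both $\Hom(S,H/S)$ and $\Ext(S,H/S)$ vanish, so the numbers
 $\langle S,A\rangle$ sum to zero. None is positive, as $\Hom(S,A)=0$.
\end{proof}

The next lemma uses the fact, central to~\cite{PSa}, that the same lists of
strict partitions are feasible for $P$-functions and for $Q$-functions.

\begin{lemma}\label{L:symmetric}
 Let $A,A'$ be two of these factors, with $\Ext(A,A')=\Ext(A',A)=0$. Then
 $\Hom(A,A^*)=0$ or $\Hom(A',A'^*)=0$.
\end{lemma}

\begin{proof}
 The system $B=A\oplus A'$ is general of its type and $\wedge^2B^*$ is acyclic.
 It suffices to show that $\dim\sH^0(\Sym^2B^*)\leq1$. Let $r=\dim B$. The
 strict partitions $\mu^i$ defined by the weights of $B$ are feasible on
 $OG(r)$, and hence on the Lagrangian Grassmannian $LG(r{-}1)$. By the tangent
 space criterion there~\cite{PS}, for general flags $F^i$ in $B_0=\C^{r-1}$ no
 non-zero symmetric form vanishes on $F^i_j\times F^i_l$ for all $i$ and all
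 $j\leq l<j+\mu^i_j$.

 Specialize $B$ to $B_0\oplus\C$, giving the line the $(p_i{+}1)$st weight, where
 $\mu^i$ has $p_i$ parts. A form in $\sH^0(\Sym^2B^*)$ satisfies these vanishing
 conditions on $B_0$, so it is zero there. Pairing with the line gives a linear
 form on $B_0$ that kills each $F^i_{p_i}$. Its square also satisfies the
 conditions, so it is zero. This leaves at most one dimension.
\end{proof}

\begin{lemma}\label{L:socle}
 Let $\delta$ and $k$ be as in Theorem~{\rm\ref{T:main}(2)}, and $H$ be general.
 \begin{enumerate}
  \item $H$ has exactly $k$ subspaces $S_1,\dotsc,S_k$ of type $\delta$. Their
   sum $K$ is direct and is the only subspace of type $k\delta$. We have
   $\langle j\delta,\tau-j\delta\rangle=0$ for $j\leq k$, and
   $\langle\delta,\delta\rangle=0$ if $k\geq2$.
  \item If a tight subspace $M$ does not contain $K$, then all factors of
   $M/(M\cap K)$ are rigid.
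 \end{enumerate}
\end{lemma}

\begin{proof}
 If $\langle\delta,\delta\rangle=0$, there is no $\Hom$ or $\Ext$ between
 non-isomorphic stable systems of type $\delta$. In this case a general system
 of type $j\delta$ is a direct sum of $j$ of them.

 (1) For the moment let $k$ be the number of factors of type $\delta$. By
 Lemma~\ref{L:factors}(4), each of them has $\langle S,A\rangle=0$, and so
 $\Ext(S,A)=0$, for all other factors $A$. This gives the numerical statements
 and shows that these factors lift to subspaces $S_a$. The incidence varieties
 for $\delta$ and $k\delta$ are irreducible and generically finite over
 $\Fl(\tau)$. So every subspace of either type is general, has only factors of
 type $\delta$, and is an $S_a$ or is $K$. Finally, suppose that $j\delta$ is
 tight. If $\langle\delta,\delta\rangle=0$, then $j\leq k$ by the first
 paragraph. Otherwise $\langle\delta,j\delta\rangle$ is $0$ or
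 $\langle\delta,\delta\rangle$, by Lemma~\ref{L:factors}(4), so $j\leq1$.

 (2) Choose $S=S_a\not\subset M$, so that $S$ embeds in $H/M$. Let $T$ be a
 non-rigid factor of $M$, of type $\delta'$, and let $M'\subset M$ be a smallest
 tight subspace with factor $T$. Every non-zero semistable quotient of $M'$ has
 the factor $T$, so $\Hom(M',H/(M'+S))=0$. Since $\Ext(M',H/M')=0$, we get
 $\Ext(M',S)=0$. Each factor $A$ of $M'$ has $\langle A,S\rangle\leq0$, so all
 of these numbers vanish. Thus
 $\langle\delta',\delta\rangle=0=\langle\delta,\delta'\rangle$, and the
 quadratic form~\eqref{E:form} is non-positive on the span of $\delta$ and
 $\delta'$. It is positive definite on the hyperplane $a=0$, so $\delta$ and
 $\delta'$ are proportional and the form vanishes on them. Applying the first
 paragraph to a common multiple gives $\delta'=\delta$. But $H/K$ has no factor
 of type $\delta$.
\end{proof}

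\section{Collisions of solutions}\label{S:branch}

The family $Y\to R$ is pulled back from the product of the spaces
$SO(V)/\operatorname{Stab}(\Omega(E^i))$. The Bruhat order of $X$ coincides with
the weak order~\cite{Pro}, so the open orbit of $\operatorname{Stab}(\Omega)$ in
a Schubert variety $\Omega$ has complement of codimension at least two. Hence
$Y$ is smooth in codimension one, and every divisor along which $\pi$ is
ramified meets $Y^\circ$.

Let $\Delta\subset R$ be an irreducible divisor and $E$ a general point of it.
The fiber over $E$ is finite, and near each of its points $\pi$ has the form
$(z_1,z_2,\dotsc)\mapsto(z_1^e,z_2,\dotsc)$. The monodromy $g_\Delta$ of a small
loop around $\Delta$ has an $e$-cycle for each point. Since $R$ is simply
connected, the conjugates of the $g_\Delta$ generate $G(\bl)$.

Suppose that some point $H$ of this fiber is \emph{ramified}, meaning $e>1$. As
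a system, $H$ is general in a component $D$ of $\{c=0\}\subset\Fl(\tau)$. The
kernel of $d\pi$ is spanned by a form $f\in\sH^0(\wedge^2H^*)$, and its image is
$T_E\Delta$. So the conormal vector $\xi=(\xi_i)\in(\wedge^2V)^s$ to $\Delta$
spans $\sH^1(\wedge^2H^*)^*$. In particular, $\xi_i\in\wedge^2H$ for
\emph{every} ramified $H$. We view $f$ and $\xi_i$ as maps $H\to H^*$ and
$H^*\to H$. Lemmas~\ref{L:simple} and~\ref{L:unobstructed} hold for any choice
of weights.

\begin{lemma}\label{L:simple}
 We have $e=2$, and $c$ vanishes to first order along $D$. The conormal vector
 to $D$ is $(\xi_if)$, and $f\xi_if\neq0$ for some $i$.
\end{lemma}

\begin{proof}
 Write $V=H\oplus H^*$, so that points near $H$ are graphs of forms
 $\varphi\in\wedge^2H^*$. For a filtration $F$ of $H$, let
 $T(F)=(\wedge^2H^*)_{\geq0}$. A filtration $E^i$ with $H\in\Omega^\circ(E^i)$
 is carried to the direct sum of some $F^i$ and its dual by a map
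 $(h,\eta)\mapsto(h+u_i\eta,\eta)$ with $u_i\in\wedge^2H$. The pairs
 $(F^i,u_i)$ smoothly parametrize these $E^i$. For small $\varphi$, the graph
 lies in $\Omega^\circ(E^i)$ exactly when
 $\varphi(1+u_i\varphi)^{-1}\in T(F^i)$. Now
 \[
   \varphi(1+u_i\varphi)^{-1}\ =\ \gamma_i^T\varphi\gamma_i\,,
   \qquad\mbox{where}\quad \gamma_i=(1+u_i\varphi)^{-1/2}\in GL(H)\,.
 \]
 After the analytic change of variables $F^i\mapsto\gamma_iF^i$, the equations
 become $\varphi\in T(F^i)$. These are linear in $\varphi$, with determinant $c$
 and corank one. So, up to smooth factors, the scheme $Y\times_RY$ near $(H,H)$
 is the hypersurface $t\,c(F)=0$, where $t$ is a new coordinate. It is also the
 hypersurface $z^e=z'^e$, which is reduced. Thus $c$ vanishes to order one. As
 $c$ is the Jacobian, $e=2$.

 If we move each $F^i$ by $a_i\in\End(H)$, the derivative of $c$ is a fixed
 non-zero multiple of $\sum\tr(\xi_ifa_i)$. This identifies the conormal vector.
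 As $e=2$, the kernel of $d\pi$ is transverse to the ramification divisor.
 Moving $H$ to the graph of $tf$ with $E$ fixed changes $F^i$ to
 $(1+tu_if)^{-1}F^i$, to first order. Therefore $\sum\tr(\xi_ifu_if)\neq0$.
\end{proof}

The \emph{support} of a list of tensors $\eta_i\in\wedge^2W$ is the span of
their images.

\begin{lemma}\label{L:symplectic}
 Let $W$ be a symplectic space, made into a self-dual system by $s$ general
 complete isotropic flags. No non-zero $\eta\in\sH^1(\wedge^2W^*)^*$ has
 isotropic support.
\end{lemma}

\begin{proof}
 Suppose that for some flags there is such an $\eta$, with support $U$. A
 non-zero morphism $\varphi\colon U\to B$ gives the non-zero element
 $(1\otimes\varphi)\eta$ of $\Ext(U,B^*)^*$. So $\langle U,B\rangle\leq0$ when
 $B\cong B^*$. This applies to $U^\perp/U$, and to $\C$ with all weights zero.

 We count the parameters of all triples (flags, $U$, $\eta$) with $U$ of this
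 type. The tangent space to the isotropic Grassmannian has pieces
 $U^*\otimes U^\perp/U$ and $\Sym^2U^*$. So the dimension of the smooth variety
 of pairs (flags, $U$) exceeds that of the space of flags by
 $\langle U,U^\perp/U\rangle+\chi(\Sym^2U^*)$. The lists
 $\eta_i\in(\wedge^2U)^i_{>0}$ form a vector bundle over it. Where the support
 is $U$, the map $\sum\eta_i\in\wedge^2U$ is a submersion. Indeed, we may move
 each flag and its $\eta_i$ separately by $GL(U)$, so a form $\psi$ annihilating
 the image of the differential has $\psi\eta_i=0$ for all $i$, and is zero. For
 triples, the excess dimension is therefore
 \[
   \langle U,U^\perp/U\rangle+\chi(\Sym^2U^*)-\chi(\wedge^2U^*)\ =\
   \langle U,U^\perp/U\rangle+\langle U,\C\rangle\ \leq\ 0\,.
 \]
 Since $\eta$ can be rescaled, the triples do not dominate the space of flags.
\end{proof}

\begin{lemma}\label{L:unobstructed}
 Every ramified point $H$ over $E$ is an unobstructed system.
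\end{lemma}

\begin{proof}
 Otherwise $D$ consists generically of critical values of the projection from
 one incidence variety. Over a general point $H$ of $D$ there is then a critical
 point $U$ at which the image of the differential contains, and so equals,
 $T_HD$. Hence the conormal vector $\zeta_i=\xi_if$ lies in $\Ext(U,H/U)^*$, and
 it satisfies~\eqref{E:obstructed}.

 Let $W$ be the symplectic space $H/\ker f$, and refine its filtrations to
 complete flags. The images $\eta_i\in\wedge^2W$ of the $\xi_i$ are not all
 zero, by Lemma~\ref{L:simple}. They sum to zero, they have isotropic support,
 and $\eta_if$ is a nilpotent map preserving the $i$th flag. The existence of
 such a list is a closed condition on $s$ complete flags in $W$.

 The stabilizer of $f$ in $GL(H)$ is connected and maps onto $Sp(W)$. Moving the
 filtrations of $H$ independently by general elements of it gives again a
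 general point of $D$, with the same $f$. So our condition holds on the closure
 of the product of the $Sp(W)$-orbits of the flags. The isotropic flags form the
 only closed orbit, so it holds for all isotropic flags. This contradicts
 Lemma~\ref{L:symplectic}.
\end{proof}

We come to the key step.

\begin{lemma}\label{L:core}
 There is a subspace $M\subset V$ that is a tight subspace of every ramified
 point over $E$, and has $\xi_i\in\wedge^2M$ for all $i$.
\end{lemma}

We call $M$ the \emph{core}. By~\eqref{E:dual}, $\wedge^2M^*$ is not acyclic.

\begin{proof}
 Each ramified $H$ has a smallest tight subspace $M(H)$ containing the support
 of $\xi$. It suffices to show that $M(H)\subset H'$ for any other ramified
 $H'$, for then $M(H')\subset M(H)$, and equality follows by symmetry.

 Let $U=H\cap H'$. It contains the support of $\xi$, so
 $\sH^1(\wedge^2U^*)\neq0$. By Lemma~\ref{L:unobstructed}, every subspace of $H$
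 has the type of a subspace of a general system. So $\theta\geq0$ on all
 subspaces of $H$, and $\sH^1(\wedge^2A^*)=0$ for a general $A$ with the type of
 $U$.

 We claim that $\theta(U)=0$. Let $u=\dim U$, and let $O\subset X\times X$ be
 the orbit of $(H,H')$. Its normal space is $\wedge^2U^*$. The tangent space of
 $\Omega^\circ(E^i)\times\Omega^\circ(E^i)$ maps onto the subspace
 $(\wedge^2U^*)^i_{\geq0}$, whose codimension we call $m_i$. So near $(H,H')$
 this product meets $O$ in codimension at least $2|\lambda^i|-m_i$ in $O$. The
 variety $Z$ of all $(E,H,H')\in Y^\circ\times_RY^\circ$ with $H\cap H'$ of this
 type is a fiber product over $O$, and therefore
 \[
   \dim Z\ \leq\ \dim R+\dim O-2\dim X+\sum m_i\ =\ \dim R-\theta(U)\,,
 \]
 as $\theta(U)=\binom u2-\sum m_i$. The identity component of the stabilizer of
 $(H,H')$ maps onto $GL(U)$ and acts separately on each $E^i$. Hence $H\cap H'$
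 is a general system on each component of $Z$, and the locus where
 $\sH^1(\wedge^2U^*)\neq0$ has dimension less than $\dim R-\theta(U)$. There are
 finitely many types and $E$ is general in a divisor, so the claim follows.

 Choose $A\subset U$ minimal among the subspaces that contain the support of
 $\xi$ and have $\theta(A)=0$. Suppose that there is a non-zero morphism
 $A\to(H/A)^*$, with kernel $A_0$. Its transpose is a surjective morphism
 $H/A\to(A/A_0)^*$. So $A^*\otimes H/A$ maps onto the kernel $J$ of
 $\wedge^2A^*\to\wedge^2A_0^*$. As $H$ is unobstructed, $\sH^1(J)=0$. Then
 $\theta(A_0)=-\chi(J)\leq0$, so $\theta(A_0)=0$. Also
 $\sH^1(\wedge^2A^*)=\sH^1(\wedge^2A_0^*)$, so $A_0$ contains the support of
 $\xi$. This contradicts the choice of $A$. Thus $\Hom(A,(H/A)^*)=0$,
 and~\eqref{E:pieces} gives
 \[
    w(A)\ =\ -\theta(H/A)\ =\ \chi(A^*\otimes(H/A)^*)\ \leq\ 0\,.
 \]
 Hence $A$ is tight, and $M(H)\subset A\subset H'$.
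\end{proof}

\section{Proof of the recursion}\label{S:proof}

Let $\alpha$ be a tight profile. Let $\widehat Y_\alpha$ be the variety of
triples $(E,U\subset H)$ with $(E,H)\in Y^\circ$ and $U$ of type $\alpha$. For
each $i$, the pairs $(E^i,U)$ that occur form one $SO(V)$-orbit. Let $Y_\alpha$
be the variety of all $(E,U)$ with each $(E^i,U)$ in that orbit. Both varieties
are smooth and irreducible. We use two facts about them.

First, the stabilizer of $U$ maps onto $GL(U)\times SO(U^\perp/U)$. So, locally
on the isotropic Grassmannian, $Y_\alpha$ is fibered with smooth irreducible
fibers over $\Fl(\alpha)\times R'$. Here $R'$ is the space of filtrations of
$U^\perp/U$ for the problem $\bl\setminus\alpha$, with weights $\tau-\alpha$.
Under $H\mapsto H/U$, the map $\widehat Y_\alpha\to Y_\alpha$ is the pullback of
the family for $\bl\setminus\alpha$. Its degree is $d(\bl\setminus\alpha)$ and
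its monodromy group is $G(\bl\setminus\alpha)$.

Second, the differential of $Y_\alpha\to R$ has as kernel and cokernel $\sH^0$
and $\sH^1$ of the tangent space at $U$ to the isotropic Grassmannian. If
$U\subset H$, this system has successive pieces
\begin{equation}\label{E:tangent}
   U^*\otimes H/U\,,\qquad U^*\otimes(H/U)^*\,,\qquad \wedge^2U^*\,.
\end{equation}

\subsection{Rigid profiles}
Let $S$ be a stable subspace of a general $H$, of rigid type $\delta$. By
Lemma~\ref{L:factors}(2), $\Hom(S,H^*)=\Hom(S,S^*)$.

Suppose that this is zero. Then for general $E$, every morphism $S\to V$ has its
image in every solution $H$. On the dense open subset of $Y_\delta$ where
$U\cong S$, the general fiber over $R$ is thus the projective space of
$\Hom(S,H)$, and $\widehat Y_\delta\to Y_\delta$ is generically the pullback of
$Y\to R$. As that fiber is irreducible, $\bl$ and $\bl\setminus\delta$ have the
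same number of solutions and the same Galois group.

If $\Hom(S,S^*)\neq0$, then $S$ occurs once as a factor, by
Lemma~\ref{L:factors}(2). It is the only subspace of type $\delta$, and
$\langle\delta,\tau-\delta\rangle=0$. So $\widehat Y_\delta\to Y$ is birational
and $Y_\delta\to R$ has degree $d(\bl)/d(\bl\setminus\delta)$. If this is $1$,
the Galois groups again agree. This proves part (1) of Theorem~\ref{T:main}.

Under the hypothesis of part (3), every stable subspace is rigid and has
$\Hom(S,S^*)\neq0$. By Lemmas~\ref{L:factors}(4) and~\ref{L:symmetric}, there is
only one. Every non-zero tight subspace contains it, so the conclusions of
Lemma~\ref{L:socle} hold with $k=1$ and $K=S$. We now treat parts (2) and (3)
together.

\subsection{The wreath product}
The map $H\mapsto K$ divides the solutions into $N$ blocks. Thus
$G(\bl)\subset G'\wr\Gamma$, where $G'=G(\bl\setminus k\delta)$ is the group
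induced on a block by its stabilizer, and $\Gamma$ is the group induced on the
set of blocks.

We first extend Lemma~\ref{L:socle} to unobstructed systems. Weights of a
subspace can only go up in a limit, which lowers $w$. So in a semistable system,
a limit of tight subspaces is tight and of the same type. The incidence variety
of a tight type is therefore smooth and proper over the unobstructed systems. In
particular, an unobstructed $H$ has exactly $k$ subspaces $S_a$ of type $\delta$
and one subspace $K$ of type $k\delta$, and they vary holomorphically with $H$.

Any tight $M\subset H$ is a limit of tight subspaces of general systems. Suppose
that $M\not\supset K$. By Lemmas~\ref{L:socle}(2) and~\ref{L:factors}(3), $M$
has a subspace of type $j\delta$ containing $j$ of the $S_a$, and the factors of
the quotient are among the rigid factors of a general system. If those $S_a$ are
jointly general, then $\wedge^2M^*$ is acyclic, by Lemma~\ref{L:factors}(2). We
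conclude that at a ramified point:
\begin{equation}\label{E:core}
 \parbox{0.8\textwidth}{\it If the core does not contain $K$, then it contains
 at least one $S_a$, and those that it contains are not jointly general.}
\end{equation}

Now let $\Delta'\subset R'$ be a branch divisor for $\bl\setminus k\delta$, and
let $y=(E,K)$ be a general point of the corresponding divisor in $Y_{k\delta}$.
Let $H/K$ be a ramified point of the smaller problem. It is unobstructed and
general in a divisor, while $K$ is general and independent of it. By
Lemma~\ref{L:free}, applied to $H/K$ and to its dual, the
systems~\eqref{E:tangent} are acyclic for $U=K$. So $Y_{k\delta}\to R$ is
\'etale at $y$, and $\widehat Y_{k\delta}\to Y$ is \'etale at $(E,K\subset H)$.
It follows that $E$ is a general point of a divisor $\Delta\subset R$ and that
$H$ is ramified. Moreover, $g_\Delta$ preserves the block converging to $y$ and
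acts on it as $g_{\Delta'}$.

Since $K$ is general, \eqref{E:core} shows that the core contains $K$. So every
ramified point over $E$ has the same subspace $K$ of type $k\delta$, and
$g_\Delta$ fixes every solution outside this one block. The elements of $G(\bl)$
supported on the block form a normal subgroup of $G'$. It contains a conjugate
of each $g_{\Delta'}$, so it is all of $G'$. As $\Gamma$ is transitive,
\[
   G(\bl)\ =\ G'\wr\Gamma\,.
\]

\subsection{The action on blocks}
Let $\Delta$ be any branch divisor, and suppose that its core contains $K$. Then
all blocks moved by $g_\Delta$ converge to one point of $Y_{k\delta}$, which is
general in a divisor lying over $\Delta$. They therefore form a single cycle.
Since $g_\Delta^2=1$, it acts on the blocks as a transposition or trivially. A
transitive group generated by transpositions is the full symmetric group. When
$k=1$ the core always contains $K$, by~\eqref{E:core}, and so $\Gamma=S_N$. This
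proves part (3), and part (2) for $k=1$.

Suppose from now on that $k\geq2$. Call a subspace $S_a$ of a ramified point $H$
\emph{critical} if $Y_\delta\to R$ is not \'etale at $(E,S_a)$.

\begin{lemma}\label{L:critical}
 There are at most two critical subspaces, and they lie in the core. If $S_a$
 and $S_b$ are both critical, then $K=\bigoplus_l S_l$ and the systems
 $S_b^*\otimes(H/K)^*$ and $S_b^*\otimes S_l^*$, for $l\neq a,b$, are acyclic.
\end{lemma}

\begin{proof}
 Over the unobstructed systems, the subspaces of type $j\delta$ form a finite
 \'etale cover. The variety of chains of types $\delta,2\delta,\dotsc,k\delta$
 is irreducible, dominant, and closed in the fiber product of these covers, so
 it too is an \'etale cover. Choose such a chain in $H$, with quotients
 $A_1,\dotsc,A_k$. Then $c$ is the product of the determinants for
 \begin{equation}\label{E:list}
   \wedge^2A_a^*\,,\quad A_a^*\otimes A_b^*\ \ (a<b)\,,\quad
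   A_a^*\otimes(H/K)^*\,,\quad \wedge^2(H/K)^*\,.
 \end{equation}
 By Lemma~\ref{L:simple} exactly one of these is not acyclic, and
 $(A_1,\dotsc,A_k,H/K)$ is general in a divisor. If one $A_a$ is not stable,
 then that condition accounts for the divisor, and the others are jointly
 general.

 Of any two $A_a$ at least one is stable, so a non-zero morphism between them is
 an isomorphism. As $\langle\delta,\delta\rangle=0$, there is no $\Ext$ between
 non-isomorphic ones. If some isomorphism class were repeated, its first
 occurrence would lift to a subspace $S$ of $K$ and its second to a subspace of
 $K/S$. Then $\Hom(S,H/S)\neq0$, which is impossible as $H$ is unobstructed and
 $\langle\delta,\tau-\delta\rangle=0$. So $K=\bigoplus S_a$ with $S_a\cong A_a$.

 By~\eqref{E:tangent}, $S_a$ is critical exactly when the non-acyclic system
 in~\eqref{E:list} involves $A_a$. It remains to show that it then lies in the
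 core $M$. The system $\wedge^2H^*/\wedge^2(H/S_a)^*$ has non-zero $\sH^1$, so
 $\xi$ maps to zero in $\wedge^2(H/S_a)$. Hence $M\cap S_a\neq0$. If $S_a$ is
 stable, this gives $S_a\subset M$. If it is not, the other $S_b$ are jointly
 general, and $S_a\subset M$ by~\eqref{E:core}.
\end{proof}

Let $\cS$ be a general fiber of $Y_\delta\to R$. Counting the points of
$\widehat Y_\delta$ gives
\begin{equation}\label{E:count}
   |\cS|\cdot d(\bl\setminus\delta)\ =\ k\cdot d(\bl)\,.
\end{equation}
Each block corresponds to a $k$-element subset $\{S_1,\dotsc,S_k\}$ of $\cS$,
which we call a \emph{frame}. Monodromy is transitive on $\cS$ and on frames. As
the variety of chains is irreducible, the stabilizer of a frame induces all $k!$
permutations of it.

Let $g=g_\Delta$, for any divisor $\Delta$. Suppose that $g$ moves $a\in\cS$ and
also moves a frame containing $a$. A solution with that frame converges to a
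ramified point, and $a$ converges to a critical subspace. Exactly two points of
$\cS$ converge to it, since $e=2$ and $\widehat Y_\delta\to Y$ is \'etale there.
The core lies in every ramified point, so by Lemma~\ref{L:critical} there are at
most two critical subspaces over $E$ altogether.

\smallskip
\emph{Case 1: the frames are disjoint.}
If $g$ moves a frame, it moves all of its points. Then $k=2$ and the core
contains $K$, so $g$ acts on blocks as a transposition. Thus $\Gamma=S_N$. Here
$|\cS|=2k$ only if $N=2$, and then $k=2$ and $\Gamma=D_2$.

\smallskip
Suppose now that the frames are not disjoint. Then for $a\neq a'$ in $\cS$, some
frame contains $a$ but not $a'$. Indeed, otherwise the double transitivity of a
frame's stabilizer would leave only one frame through $a$. So every point moved
by $g$ lies in a frame moved by $g$. Hence $g$ acts on $\cS$ trivially, as a
transposition, or as a double transposition $(a\,a')(b\,b')$. In the last case,
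\begin{equation}\label{E:parity}
  \parbox{0.8\textwidth}{\it a frame contains exactly one of $a,a'$ if and only
  if it contains exactly one of $b,b'$.}
\end{equation}
This is because such a frame is moved, so its points have distinct limits, which
include both critical subspaces.

\smallskip
\emph{Case 2: a double transposition occurs.}
General orbits in $\Fl(\delta)$ have codimension one, so there is a non-constant
invariant rational function $t$. Its values at the points of $\cS$ are
non-constant algebraic functions of $E$. Call two points \emph{related} if these
functions are algebraically dependent over $\C$. This is an equivalence
relation, preserved by monodromy. Two points are unrelated exactly when they are
jointly general systems. So a frame meets each class at most once.

The classes are not singletons. To see this, take a solution $H$ near $\Delta$
whose frame contains $a$ and $b$, but not $a'$ or $b'$. Since the subspace $b'$
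is not in $H$, it has a non-zero morphism to $V/H=H^*$. It has the same limit as
$b$, so by Lemma~\ref{L:critical} it has no non-zero morphism to $(H/K)^*$, or
to the dual of any member of the frame other than $a$ and $b$. Thus it has one
to $a^*$ or to $b^*$. By Lemma~\ref{L:factors}(2), $b'$ is related to $a$ or to
$b$.

There are at least $k\geq2$ classes, all of the same size, so some generator $g$
moves a class. It moves at most four points, so the classes have size two. A
generator that moves a class exchanges exactly two classes, and
by~\eqref{E:parity} a frame meets both or neither. These exchanges connect all
the classes. So every frame meets every class, and $|\cS|=2k$.

The monodromy group of $\cS$ is now a group of signed permutations that contains
the stabilizer $S_k$ of a frame. Its sign changes form an $S_k$-stable subgroup
of $\{\pm1\}^k$. This is not contained in $\{\pm(1,\dotsc,1)\}$, as the frames
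are not disjoint. It therefore consists of all sign changes or of all even ones,
and $\Gamma$ is $B_k$ or $D_k$.

\smallskip
\emph{Case 3: only transpositions occur.}
The monodromy group of $\cS$ is then the full symmetric group, and every
$k$-element subset is a frame. We show that $|\cS|=k+1$, so that $\Gamma=S_N$.

Consider a general point $(E,S\subset H)$ of the divisor in $\widehat Y_\delta$
where $H/S$ is general and $S$ is isomorphic to one of its subspaces. Then $S$
is general. The map $\Ext(H/S,S)\to\Ext(S,S)=\C$ is onto and the extension is
general, so $\Hom(S,H)=\C$. Hence $H$ has finitely many stable subspaces of type
$\delta$, and our divisor maps onto a divisor in $Y$. By
Lemmas~\ref{L:factors}(2) and~\ref{L:symmetric}, $S^*\otimes S^*$ is acyclic,
and then so is $\wedge^2H^*$. Thus $\pi$ is \'etale at $H$, and $E$ is general
in a divisor $\Delta$. On the other hand, $Y_\delta\to R$ is ramified at
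$(E,S)$, as $\Hom(S,H/S)\neq0$. So $g_\Delta$ is a transposition $(a\,a')$ of
two points converging to $S$.

It moves every frame that contains $a$ but not $a'$. So $\Delta$ is a branch
divisor, and its core lies in the limit of every solution with such a frame. If
$|\cS|\geq k+2$, these frames have only $a$ in common. Then $S$ is the only
subspace of type $\delta$ in the core. As $S$ is general and $k\geq 2$, this
contradicts~\eqref{E:core}.

\smallskip
In all three cases, $\Gamma$ is $B_k$ or $D_k$ when $|\cS|=2k$, and is $S_N$
otherwise. By~\eqref{E:count}, $|\cS|=2k$ exactly when
$d(\bl)=2d(\bl\setminus\delta)$. This completes the proof of
Theorem~\ref{T:main}.\qed

\section{Remarks on the Lagrangian Grassmannian}

Feasibility does not distinguish Schur $P$-functions from $Q$-functions, but our
argument does. On the Lagrangian Grassmannian the form $f$ is symmetric, and the
term $\langle U,\C\rangle$ in the proof of Lemma~\ref{L:symplectic} changes
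sign. Lemma~\ref{L:unobstructed} is then false. For example, the problem
$(1),(1),(1)$ on $LG(2)$ has two solutions. Each is a plane $H$ with three
marked lines, and the solutions collide when two of these lines coincide, which
makes $H$ obstructed. The Galois groups for $Q$-functions remain to be found.

We have also not decided which sequences of factors $S_N$, $B_k$, and $D_k$
arise as $\bl$ ranges over all problems on orthogonal Grassmannians.
Theorem~\ref{T:main} turns this into a question about Horn inequalities and the
Littlewood-Richardson numbers for $P$-functions.

\end{document}
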